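\documentclass[10pt]{article}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Fb}{\overline{\mathbb F}_p}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\e}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Der}{Der}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}

\begin{document}
\title{Rigid birational models of algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
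\maketitle

\begin{abstract}
A complex variety of dimension at least three is shown to be birational to a variety defined over a number field if and only if it has a smooth projective model $Y$ with $H^1(Y,T_Y)=0$. This is a converse to a theorem of Shimura, and a higher dimensional analogue of Belyi's theorem. More generally, the least number of moduli of a smooth projective model equals the least transcendence degree of a field of definition of the birational class. Both statements fail for curves and surfaces.
\end{abstract}

\tableofcontents

\section{Introduction}

Call a smooth projective variety $Y$ \emph{rigid} if $H^1(Y,T_Y)=0$. Shimura \cite{shimura} observed that a rigid complex variety can be defined over a number field. Roughly speaking, the transcendental numbers in its equations can be varied without changing it (see \cite{peters} for a survey). The converse is plainly false. For curves, Belyi's theorem \cite{belyi} repairs it by adding structure: a curve is defined over a number field exactly when it covers $\PP^1$ with at most three branch points, and such a covering has no deformations. It is an old problem to characterize varieties over number fields by rigidity in higher dimensions as well. The purpose of this paper is to show that from dimension three on, no added structure is needed. The converse of Shimura's theorem is true up to birational equivalence.

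Earlier approaches retain an auxiliary map or divisor. Paranjape \cite{paranjape} showed that a surface over $\Qb$ covers the plane with branch locus inside a curve which is rigid for equisingular deformations, and he asked for extensions to higher dimensions. Gonz\'alez-Diez \cite{gd} gave a criterion for surfaces in terms of Lefschetz pencils, and this was carried over to classes of complete intersections by Javanpeykar \cite{jav} and Ovcharenko \cite{ov}. Varieties that are themselves rigid have come from rather special sources, such as locally symmetric spaces, quotients of products of curves, and covers branched along line arrangements \cite{bc,bg}. Even the existence of examples of every Kodaira dimension is recent. As far as we know, it was not known whether an arbitrary abelian or quintic threefold over $\Qb$ has a rigid model.

The method is easiest to see on a ruled surface. Let $C$ be a curve over $\Qb$. Draw on $C\times \PP^1$ finitely many vertical lines and finitely many graphs of rational functions, some of them constant. Now deform the picture, insisting that curves which meet continue to meet. If $f$ has simple zeros and poles, then the graphs of $f$ and $af$ meet the horizontal curves of heights $0$ and $\infty$ in the same points, so the two functions remain proportional. It follows that the heights of the horizontal curves move in a way that respects multiplication. The pair $f, 1-f$ does the same for subtraction. With enough curves in the picture, the heights are forced to remain algebraic. So they cannot move at all, and then neither can $C$.

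Two observations transfer this to a variety $X$ of dimension $n\ge 3$. First, a complete intersection curve $C\subset X$ of high degree acts as a one dimensional skeleton, in the sense that a first order deformation of $(X,C)$ is determined by its restriction to $C$. Second, when $C$ is blown up, a copy of $C\times\PP^1$ appears in the exceptional divisor. The points and curves of our picture then have codimension at least two. They can be blown up in turn, and this makes their incidences part of the variety. The difficulty is that each new centre brings moduli of its own, and we have to arrange that none of these survive.

Over a general algebraically closed field $k$, some deformations are unavoidable. A derivation of $k$ moves the coefficients of the equations, and this defines a Kodaira--Spencer map $\kappa:\Der(k)\to H^1(Y,T_Y)$ (section~\ref{sect:twists}). The main result says that all other deformations can be removed.

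\begin{thm}\label{thm:main}
Let $k$ be an algebraically closed field of characteristic $0$, or let $k=\Fb$. Let $X$ be a smooth projective $k$-variety of dimension at least $3$. There is a smooth projective variety $X'$, obtained from $X$ by a finite sequence of blow ups of points and smooth curves, such that:
\begin{enumerate}
\item $H^0(X',T_{X'})=0$.
\item The map $\kappa:\Der(k)\to H^1(X',T_{X'})$ is surjective.
\item In particular, $X'$ is rigid when $k=\Qb$ or $k=\Fb$.
\end{enumerate}
\end{thm}

For a complex variety $X$, let $t(X)$ be the least transcendence degree of an algebraically closed subfield $k\subset\C$ such that $X$ is birational to a variety defined over $k$.

\begin{thm}\label{thm:moduli}
Let $X$ be a complex variety of dimension at least $3$.
\begin{enumerate}
\item $X$ is birational to a variety defined over a number field if and only if it is birational to a rigid variety.
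\item The minimum of $\dim H^1(Y,T_Y)$, over all smooth projective $Y$ birational to $X$, is $t(X)$.
\item The minimum is attained by a model whose Kuranishi space is smooth.
\end{enumerate}
The first two statements are false in dimensions $1$ and $2$.
\end{thm}

Several of the ingredients have a history. Encoding arithmetic by incidences goes back to von Staudt. It underlies Mn\"ev's universality theorem \cite{mnev} and its applications to deformation theory by Vakil \cite{vakil} and Easton and Vakil \cite{ev}. Blowing up a subvariety in order to make it persist under deformation rests on work of Horikawa \cite{horikawa}. This device was applied to graphs of maps by Voisin \cite{voisin}, and to lifting problems in \cite{ls,az}. The use of subvarieties as skeleta is familiar from the work of Beilinson and Nori on cohomology \cite{nori}, although the version needed here is only the lemma of Enriques, Severi and Zariski. What is new is a configuration which exists on a blow up of any given $X$, and which has no moduli beyond those of the ground field.

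The models $X'$ are very far from minimal, and they have to be in general. We also do not settle the stronger form of the Belyi problem considered by Braungardt \cite{braungardt}, which asks whether every variety over $\Qb$ is birational to an \'etale cover of a moduli space of curves. Some consequences for families and for motives are given in the last section.

\bigskip
{\em Notation:} Through section~\ref{sect:models}, $k$ is as in theorem~\ref{thm:main}, and $A=k[\e]/(\e^2)$. Varieties are irreducible, points are closed, and curves are smooth, connected and projective unless stated otherwise. The word \emph{deformation} always means deformation over $A$, and a \emph{section} of an $A$-scheme is an $A$-valued point, regarded as a subscheme. Projective bundles parametrize lines. The space of derivations of $k$ into itself is $\Der(k)$. In characteristic $0$, its dimension is the transcendence degree of $k$ when that is finite. It vanishes for $k=\Fb$.

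\section{First order deformations}

\subsection{Twists}\label{sect:twists}

A deformation of a $k$-scheme $V$ is a flat $A$-scheme $\wt V$ together with an identification of its closed fibre with $V$. A deformation in $\wt V$ of a closed subscheme $Z\subset V$ is an $A$-flat closed subscheme $\wt Z$ with closed fibre $Z$. Isomorphisms of deformations are required to induce the identity on closed fibres.

When $V$ is smooth, its deformations are classified by $H^1(V,T_V)$, and the automorphism group of each is $H^0(V,T_V)$. When $Z$ is also smooth, set
$$T_V\langle Z\rangle=\ker[T_V\to N_{Z/V}].$$
Deformations of the pair $(V,Z)$ are Zariski locally trivial, and they are classified by $H^1(V,T_V\langle Z\rangle)$ \cite[\S 3.4.4]{sernesi}. We will use the following elementary facts.
\begin{enumerate}
\item[(D1)] An $A$-morphism between deformations is a closed immersion, or an isomorphism, if it is so on closed fibres. In particular, if one deformation of $Z$ in $\wt V$ contains another, then they are equal.
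\item[(D2)] A deformation of a smooth variety has no embedded points. So it is the schematic closure of any nonempty open subscheme.
\item[(D3)] If $\wt D$ is a deformation of a curve, then $H^0(\wt D,\OO)=A$. So an $A$-morphism from $\wt D$ which is constant on $D$ factors through a section of the target.
\item[(D4)] If a curve and a smooth divisor in a smooth variety $V$ meet transversally at $p$, then near $p$, any deformations of them in $\wt V$ intersect in a section.
\end{enumerate}

A derivation $\delta\in\Der(k)$ determines a ring homomorphism
$$\phi_\delta:k\to A,\qquad \phi_\delta(c)=c+\e\,\delta(c).$$

\begin{defn}
The \emph{twist} $V^\delta$ of a $k$-scheme $V$ is its base change along $\phi_\delta$.
\end{defn}

This is a deformation of $V$. Subschemes and morphisms can be twisted in the same way. Since $\phi_\delta$ is flat, twisting commutes with blowing up. We have $(\PP^r)^\delta=\PP^r_A$, and the twist of the point $c\in k\subset \PP^1$ is the section $\phi_\delta(c)$. For $V$ smooth, let $\kappa(\delta)\in H^1(V,T_V)$ be the class of $V^\delta$.

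Suppose that $V$ is the geometric generic fibre of a smooth projective family over a smooth $\Qb$-variety $B$, so that $k=\overline{\Qb(B)}$. Then $\Der(k)$ is the tangent space of $B$ at this geometric point, and $V^\delta$ is the restriction of the family to the tangent vector $\delta$. So $\kappa$ is the usual Kodaira--Spencer map, and in particular it is $k$-linear.

\subsection{Confining a curve}

The next lemma will be used repeatedly, both to keep a curve inside a subvariety and to keep it from moving at all.

\begin{lemma}\label{lemma:confine}
Let $D\subseteq Y\subseteq W$ be closed embeddings of smooth varieties, with $D$ a curve. Let $\wt D$ and $\wt Y$ be deformations of $D$ and $Y$ in a deformation $\wt W$. Suppose that $Q\subset D$ is a finite, possibly empty, set such that
\begin{enumerate}
\item[(a)] each point of $Q$ lifts to a section lying on both $\wt D$ and $\wt Y$,
\item[(b)] $H^0(D,N_{Y/W}|_D(-Q))=0$.
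\end{enumerate}
Then $\wt D\subseteq \wt Y$. If $D=Y$, then $\wt D=\wt Y$.
\end{lemma}

\begin{proof}
Let $\wt I$ be the ideal of $\wt Y$. Since $D\subseteq Y$, restriction to $\wt D$ gives a map
$$\nu:\wt I\to \e\,\OO_{\wt D}\cong \OO_D .$$
It factors through $\wt I\otimes\OO_D$, which is $N_{Y/W}^\vee|_D$ because $\wt Y$ is flat. So $\nu$ can be viewed as an element of $H^0(D,N_{Y/W}|_D)$, and it is zero exactly when $\wt D\subseteq\wt Y$. Let $\wt q$ be a section through $q\in Q$ as in (a). A local section $u$ of $\wt I$ restricts to $\e\,\nu(u)(q)$ on $\wt q$, and this is zero because $\wt q\subset \wt Y$. Therefore $\nu$ vanishes along $Q$, and $\nu=0$ by (b). The last statement follows from (D1).
\end{proof}

\subsection{Blow ups}

The following is well known (cf.\ \cite{horikawa,ls}). We include the short proof.

\begin{lemma}\label{lemma:blowup}
Let $V$ be a smooth variety, let $Z\subset V$ be a smooth closed subscheme of pure codimension at least $2$, and let $\sigma:W\to V$ be the blow up along $Z$. Then
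$$H^i(W,T_W)\cong H^i(V,T_V\langle Z\rangle)$$
for all $i$. Every deformation of $W$ is isomorphic to the blow up of $\wt V$ along $\wt Z$, for some deformation $(\wt V,\wt Z)$ of the pair.
\end{lemma}

\begin{proof}
Let $N=N_{Z/V}$, let $\pi:E=\PP(N)\to Z$ be the exceptional divisor, and let $j:E\to W$ be the inclusion. There is an exact sequence \cite[lemma 15.4]{fulton}
$$0\to T_W\to\sigma^*T_V\to j_*(\pi^*N/\OO_E(-1))\to 0 .$$
We have $R\sigma_*\OO_W=\OO_V$ and $R\pi_*\OO_E(-1)=0$. So $R\sigma_*$ takes the right hand map to the natural surjection $T_V\to N$. Therefore $R\sigma_*T_W=T_V\langle Z\rangle$, which gives the first statement. This identification is the obvious one over $V-Z$.

Thus a class in $H^1(W,T_W)$ is represented by the lift of a cocycle $\theta_{ab}$ with values in $T_V\langle Z\rangle$, for an affine cover $\{U_a\}$ of $V$. The automorphisms $1+\e\theta_{ab}$ glue the trivial deformations of the pairs $(U_a,Z\cap U_a)$ to a deformation $(\wt V,\wt Z)$. Its blow up is glued from trivial deformations of the $\sigma^{-1}U_a$ by means of the lifted vector fields, so it has the given class.
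\end{proof}

\begin{defn}
A \emph{configuration} consists of a smooth projective variety $W$ of dimension at least $3$, a finite set of points $\Sigma\subset W$, and distinct curves $D_1,\ldots,D_r\subset W$. A deformation of it consists of a deformation $\wt W$, sections $\wt p$ lifting the points $p\in\Sigma$, and deformations $\wt D_i\subset\wt W$, such that $\wt p\subset\wt D_i$ whenever $p\in D_i$.
\end{defn}

Given a configuration, let $W_0$ be the blow up of $W$ along $\Sigma$. For $i\ge1$, let $W_i$ be the blow up of $W_{i-1}$ along the strict transform $D_i'$ of $D_i$. Since $D_i$ is a smooth curve, $D_i'\to D_i$ is an isomorphism. So each $W_i$ is smooth and projective. We call $W'=W_r$ the \emph{blow up of the configuration}. Note that the curves are allowed to be tangent, and to meet outside $\Sigma$.

\begin{lemma}\label{lemma:config}
Every deformation $\wt W'$ of $W'$ gives rise to a deformation of the configuration. If the latter is isomorphic to the twist of the configuration by $\delta$, then $\wt W'\cong (W')^\delta$.
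\end{lemma}

\begin{proof}
By applying lemma~\ref{lemma:blowup} repeatedly, we obtain a tower
$$\wt W'\cong\wt W_r\to\cdots\to\wt W_0\to\wt W ,$$
where $\wt W_0$ is the blow up along sections $\wt p$ lifting the points of $\Sigma$, and $\wt W_i$ is the blow up along a deformation $\wt D_i'$ of $D_i'$. The map $\wt D_i'\to\wt W$ is a closed immersion by (D1). Let $\wt D_i$ be its image.

Suppose that $p\in\Sigma$ lies on $D_i$. The strict transform of $D_i$ in $W_0$ meets the exceptional divisor over $p$ transversally. By (D4), the image of $\wt D_i'$ in $\wt W_0$ meets the exceptional divisor over $\wt p$ in a section. This section maps to $\wt p$, so $\wt p\subset \wt D_i$. Thus we have a deformation of the configuration.

The tower can be recovered from this deformation. Indeed, $\wt W_{i-1}\to\wt W$ is an isomorphism over a neighbourhood $U$ of the generic point of $D_i$, and by (D2), $\wt D_i'$ is the schematic closure of the preimage of $\wt D_i\cap U$. The same procedure recovers the tower of the $W_i^\delta$ from the twisted configuration. This proves the second statement.
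\end{proof}

\section{Marked curves}

\subsection{Partial derivations}

We first check that finitely many relations, of two simple kinds, are enough to recognize a derivation.

\begin{defn}
Let $\Lambda\subset k$ be a finite set containing $0$ and $1$. A \emph{lifting} of $\Lambda$ is a map $\Lambda\to A$, $c\mapsto\wt c$, with $\wt c\equiv c \pmod \e$, $\wt 0=0$ and $\wt 1=1$, such that
\begin{enumerate}
\item[(L1)] $\wt{ab}=\wt a\,\wt b$ whenever $a,b,ab\in\Lambda$,
\item[(L2)] $\wt{1-a}=1-\wt a$ whenever $a,1-a\in\Lambda$.
\end{enumerate}
\end{defn}

\begin{lemma}\label{lemma:arith}
Any finite set $\Lambda_0\subset k$ is contained in a finite set $\Lambda\ni 0,1$, such that every lifting of $\Lambda$ is the restriction of $\phi_\delta$ for some $\delta\in\Der(k)$.
\end{lemma}

\begin{proof}
Choose elements $t=(t_1,\ldots,t_d)$ of $\Lambda_0$ which form a transcendence basis for the field generated by $\Lambda_0$. (When $k=\Fb$, we have $d=0$.) By our assumption on $k$, each $c\in\Lambda_0$ is separable over the field generated by $t$. So there is a polynomial $R_c\in\Z[T_1,\ldots,T_d,U]$ such that $c$ is a simple root of $R_c(t,U)$. Fix a way of building $R_c$ from $0$, $1$ and the variables by a finite sequence of multiplications and subtractions. Let $\Lambda$ consist of
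\begin{enumerate}
\item[(i)] the elements of $\Lambda_0$, together with $0$, $1$ and $-1$,
\item[(ii)] the values $G(t,c)$, for each $c\in\Lambda_0$ and each polynomial $G$ in the sequence leading to $R_c$,
\item[(iii)] the elements $b/a$ and $1-b/a$, for each subtraction $a-b$ with $a\ne0$ that occurs in computing these values.
\end{enumerate}

Suppose that we are given a lifting of $\Lambda$. Then $\wt{-1}=-1$. This is trivial in characteristic $2$, and otherwise it follows from $(\wt{-1})^2=1$. The lifting respects each of the above subtractions. For $a\neq0$, (L1) and (L2) give
$$\wt{a-b}=\wt a\,\bigl(1-\wt{b/a}\bigr)=\wt a-\wt b,$$
and for $a=0$ we use $-b=(-1)b$. By induction along the sequence, the lift of $G(t,c)$ is $G(\wt t,\wt c)$ for each $G$ in (ii). In particular $R_c(\wt t,\wt c)=0$.

Choose $\delta\in\Der(k)$ with $\phi_\delta(t_i)=\wt t_i$ for all $i$. This is possible because the $t_i$ are algebraically independent, and the characteristic is $0$ if $d>0$. Now $\wt c$ and $\phi_\delta(c)$ are roots of $R_c(\wt t,U)$ which lift the same simple root, so they are equal. Thus the lifting agrees with $\phi_\delta$ on the elements in (i), and therefore on those in (ii). By (L1) and (L2), it also agrees on those in (iii).
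\end{proof}

\subsection{Markings}

\begin{defn}
A \emph{marking} of a curve $C$ consists of a finite set of points $P\subset C$ and a finite set $\F$ of morphisms $C\to\PP^1$, which includes the constant maps $0,1,\infty$. A deformation of $(C,P,\F)$ consists of a deformation $\wt C$, sections $\wt p$ lifting the points $p\in P$, and $A$-morphisms $\wt h:\wt C\to\PP^1_A$ lifting the maps $h\in\F$, such that $\wt 0=0$, $\wt 1=1$, $\wt\infty=\infty$, and
\begin{equation}\label{eq:incidence}
\wt h_1(\wt p)=\wt h_2(\wt p)\quad\text{whenever}\quad h_1(p)=h_2(p).
\end{equation}
\end{defn}

\begin{prop}\label{prop:marking}
Given a curve $C$ and an integer $N$, there is a marking such that:
\begin{enumerate}
\item $|P|>N$, and $|P|>\deg h$ for all $h\in\F$.
\item Every deformation of $(C,P,\F)$ is isomorphic to its twist by some $\delta\in\Der(k)$.
\end{enumerate}
\end{prop}

Condition \eqref{eq:incidence} does not record orders of contact. So in contrast to Belyi's theorem, we want to start from a function with little ramification.

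\begin{lemma}\label{lemma:function}
There is a finite morphism $f:C\to\PP^1$ which is \'etale over $0,1,\infty$, and which is \'etale at one or more points of every fibre.
\end{lemma}

\begin{proof}
Let $\gamma$ be the genus of $C$. A complete linear system of degree $e\ge 2\gamma+4$ is base point free of dimension $e-\gamma$. A divisor in it with no point of multiplicity one is supported on at most $e/2$ points. So such divisors lie in a closed set of dimension at most $e/2\le e-\gamma-2$. A general pencil misses this set and has no base points. It defines a morphism which is \'etale at some point of every fibre. This morphism has finitely many branch points, and we choose the coordinate on $\PP^1$ so that $0,1,\infty$ are not among them.
\end{proof}

\begin{proof}[Proof of proposition~\ref{prop:marking}]
Choose $f$ as in the lemma, and extend it to a closed embedding
$$g=(g_1,\ldots,g_s):C\to(\PP^1)^s,\qquad g_1=f .$$
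For example, we can adjoin all ratios of homogeneous coordinates in a nondegenerate projective embedding. Let $N_g$ be the normal bundle. Choose a finite set $P_0\subset C$ so large that $|P_0|$ exceeds $N$ and each $\deg g_i$, and so that $H^0(C,N_g(-P_0))=0$. Let $\Lambda_0$ be the set of finite values $g_i(p)$ with $p\in P_0$, and let $\Lambda\supseteq\Lambda_0$ be given by lemma~\ref{lemma:arith}. Set
\begin{align*}
P&=P_0\cup\{q\in C\mid f(q)\in\Lambda\cup\{\infty\}\text{ and $f$ is \'etale at $q$}\},\\
\F&=\Lambda\cup\{\infty\}\cup\{g_1,\ldots,g_s\}\cup\{1-f\}\cup\{af\mid a\in\Lambda,\ a\ne0\},
\end{align*}
where elements of $\Lambda\cup\{\infty\}$ are regarded as constant maps. The first statement is clear. Note that $P$ contains the whole of $f^{-1}\{0,1,\infty\}$, and at least one point over each element of $\Lambda$.

Suppose that we are given a deformation of $(C,P,\F)$. By (D3), each constant $c\in\Lambda$ deforms to a constant $\wt c\in A$. By \eqref{eq:incidence},
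\begin{equation}\label{eq:values}
\wt h(\wt p)=\wt c\quad\text{whenever}\quad h\in\F,\ p\in P,\ h(p)=c\in\Lambda\cup\{\infty\}.
\end{equation}
We claim that $c\mapsto\wt c$ is a lifting.

Suppose that $h\in\F$ is nonconstant and \'etale over $c\in\{0,1,\infty\}$, and that $h^{-1}(c)\subseteq P$. Then $\wt h^{-1}(c)$ is finite and \'etale over $A$. So by \eqref{eq:values}, it is the disjoint union of the sections $\wt p$ with $h(p)=c$. It follows that $\wt{af}$ and $\wt f$ have the same divisors of zeros and poles, for $a\in\Lambda-\{0\}$. Their ratio is a global unit, and therefore an element of $A$ by (D3). Evaluating at $\wt p$, where $f(p)=1$, shows that
\begin{equation}\label{eq:af}
\wt{af}=\wt a\,\wt f .
\end{equation}
Similarly, $\wt{1-f}$ and $1-\wt f$ have the same divisors of zeros and poles. Both take the value $1$ at $\wt p$ when $f(p)=0$. Therefore
\begin{equation}\label{eq:1f}
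\wt{1-f}=1-\wt f .
\end{equation}
Given $b\in\Lambda$, choose $q\in P$ with $f(q)=b$. If $ab\in\Lambda$, then evaluating \eqref{eq:af} at $\wt q$ gives $\wt{ab}=\wt a\,\wt b$. If $1-b\in\Lambda$, then evaluating \eqref{eq:1f} at $\wt q$ gives $\wt{1-b}=1-\wt b$. Since (L1) is trivial for $a=0$, the claim is proved.

By lemma~\ref{lemma:arith}, there is a derivation $\delta$ with $\wt c=\phi_\delta(c)$ for all $c\in\Lambda$. The map $\wt g=(\wt g_1,\ldots,\wt g_s)$ embeds $\wt C$ in $(\PP^1_A)^s$ by (D1), and \eqref{eq:values} shows that $\wt g(\wt p)=g(p)^\delta$ for $p\in P_0$. So $\wt g(\wt C)$ and $g(C)^\delta$ are two deformations of $g(C)$ with a common section through each point of $g(P_0)$. They coincide by lemma~\ref{lemma:confine}.

We may therefore identify $\wt C$ with $C^\delta$ in such a way that $\wt g_i=g_i^\delta$ for all $i$, and $\wt p=p^\delta$ for $p\in P_0$. In particular $\wt f=f^\delta$. Equations \eqref{eq:af} and \eqref{eq:1f} now show that $\wt h=h^\delta$ for every $h\in\F$. Finally, let $q\in P-P_0$. By \eqref{eq:values}, the sections $\wt q$ and $q^\delta$ have the same image under $f^\delta$. Since this map is \'etale at $q$, they are equal.
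\end{proof}

\section{Rigid models}\label{sect:models}

\subsection{A one dimensional skeleton}

\begin{lemma}\label{lemma:skeleton}
Let $V$ be a smooth projective variety of dimension $n\ge2$, let $F\subset V$ be a smooth divisor, and let $\Theta\subset F$ be a finite set. There is an ample line bundle $M$, and a curve $C\subset V$ of genus at least $2$ cut out by $n-1$ sections of $M$, such that:
\begin{enumerate}
\item $C$ contains $\Theta$, and it is transversal to $F$ at these points.
\item $H^0(V,T_V\langle C\rangle)=0$.
\item Two deformations of $(V,C)$ are isomorphic if they induce isomorphic deformations of $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M$ be a sufficiently high power of an ample line bundle. Then the sections of $M$ vanishing on $\Theta$ embed the blow up of $V$ along $\Theta$, and their differentials at each point of $\Theta$ span the cotangent space. By Bertini's theorem, $n-1$ general such sections cut out a smooth connected curve $C$, whose tangent line at each point of $\Theta$ is general. This gives the first statement. The genus is at least $2$, because $(K_V+(n-1)M)\cdot M^{n-1}>0$.

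By Serre duality and Serre vanishing, we may also assume that
$$H^i(V,T_V\otimes M^{-j})=0\quad\text{for } i<n,\ j\ge1 .$$
The ideal $I_C$ has a Koszul resolution
$$0\to K_{n-1}\to\cdots\to K_1\to I_C\to0,$$
where $K_j$ is a sum of copies of $M^{-j}$. For $i\le1$ and $j\le n-1$, we have $i+j-1<n$, and so $H^{i+j-1}(V,T_V\otimes K_j)=0$. Therefore $H^i(V,T_V\otimes I_C)=0$ for $i=0,1$. The exact sequence
$$0\to T_V\otimes I_C\to T_V\langle C\rangle\to T_C\to0$$
shows that $H^i(V,T_V\langle C\rangle)\to H^i(C,T_C)$ is injective for $i=0,1$. Since $H^0(C,T_C)=0$, this proves the remaining statements.
\end{proof}

\subsection{The configuration}

Let $X$ be a smooth projective variety of dimension $n\ge3$. If we simply drew a marking on the exceptional divisor over a skeleton, the whole drawing could still be moved by automorphisms of the fibre. To prevent this, we first blow up a point, and tie the drawing to three lines in its exceptional divisor.

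\begin{constr}\label{constr:main}
Let $V$ be the blow up of $X$ at a point, with exceptional divisor $F\cong\PP^{n-1}$. Choose four coplanar points $\tau,\tau_0,\tau_1,\tau_\infty\in F$, no three of which are collinear. For $c\in\{0,1,\infty\}$, let $L_c\subset F$ be the line joining $\tau$ to $\tau_c$. Apply lemma~\ref{lemma:skeleton} to these four points to obtain $M$ and $C\subset V$.

Let $W$ be the blow up of $V$ along $C$. Since $N_{C/V}\cong (M|_C)^{\oplus(n-1)}$, the exceptional divisor and its normal bundle are
\begin{equation}\label{eq:NE}
E=C\times\PP^{n-2},\qquad N_{E/W}=M|_C\boxtimes\OO(-1).
\end{equation}
Let $L_c'\subset W$ be the strict transform of $L_c$. Because $C$ is transversal to $F$ at the four points, $L_c'$ meets $E$ transversally above $\tau$ and above $\tau_c$. Let $r_c$ be the point of intersection above $\tau$. The fibre of $E$ over $\tau$ is
$$\PP(T_\tau V/T_\tau C)\cong\PP(T_\tau F),$$
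and $r_c$ corresponds to the direction of $L_c$. So $r_0,r_1,r_\infty$ are distinct and collinear. Identify the line of $\PP^{n-2}$ which they span with $\PP^1$, in such a way that $r_c=(\tau,c)$. We obtain a surface
\begin{equation}\label{eq:NS}
S=C\times\PP^1\subseteq E,\qquad N_{S/E}=\OO_C\boxtimes\OO(1)^{\oplus(n-3)} .
\end{equation}

Choose a marking $(P,\F)$ of $C$ as in proposition~\ref{prop:marking}, with $N=\deg M|_C$. Consider the configuration in $W$ whose curves, in any order, are
\begin{enumerate}
\item[(i)] the fibres $\Phi_p=\{p\}\times\PP^1\subset S$, for $p\in P$,
\item[(ii)] the graphs $\Gamma_h\subset S$, for $h\in\F$,
\item[(iii)] the three curves $L_0',L_1',L_\infty'$,
\end{enumerate}
and whose set of points is
$$\Sigma=\{(p,h(p))\mid p\in P,\ h\in\F\}\cup\{r_0,r_1,r_\infty\}.$$
Define $X'$ to be the blow up of this configuration.
\end{constr}

\subsection{Deformations of the configuration}

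\begin{prop}\label{prop:key}
Every deformation of the configuration of construction~\ref{constr:main} is isomorphic to its twist by some $\delta\in\Der(k)$.
\end{prop}

\begin{proof}
Fix a deformation, and denote its members by tildes. By lemma~\ref{lemma:blowup}, we may assume that $\wt W$ is the blow up of a deformation $\wt V$ along a deformation $\wt C$. The exceptional divisor $\wt E$ is a deformation of $E$, and it is a projective bundle over $\wt C$. There are five steps.

\medskip
{\em Step 1: The fibres and graphs stay in $\wt E$.}
By \eqref{eq:NE}, $N_{E/W}$ has degree $-1$ on $\Phi_p$. So $\wt\Phi_p\subset\wt E$ by lemma~\ref{lemma:confine} with $Q=\emptyset$. For each $p\in P$, the given section through $(p,h(p))$ lies on $\wt\Gamma_h$ and on $\wt\Phi_p\subset\wt E$. The degree of $N_{E/W}$ on $\Gamma_h$ is
$$\deg M|_C-\deg h<|P| .$$
So the same lemma shows that $\wt\Gamma_h\subset\wt E$. By (D1), $\wt\Gamma_h$ projects isomorphically onto $\wt C$.

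\medskip
{\em Step 2: They stay in a ruled surface.}
The curves $\wt\Gamma_0$ and $\wt\Gamma_\infty$ are disjoint, so they span a $\PP^1$-subbundle $\wt S\subseteq\wt E$. This is a deformation of $S$. We apply lemma~\ref{lemma:confine} inside $\wt E$, using \eqref{eq:NS}. The curve $\wt\Phi_p$ shares with $\wt S$ the sections through $(p,0)$ and $(p,\infty)$, and $N_{S/E}|_{\Phi_p}$ is a sum of line bundles of degree $1$. Therefore $\wt\Phi_p\subset\wt S$. It follows that $\wt\Gamma_h$ shares $|P|$ sections with $\wt S$. As $N_{S/E}|_{\Gamma_h}$ is a sum of line bundles of degree $\deg h<|P|$, we get $\wt\Gamma_h\subset\wt S$.

\medskip
{\em Step 3: The ambient variety is a twist.}
There is a unique trivialization
\begin{equation}\label{eq:triv}
\wt S\cong\wt C\times\PP^1
\end{equation}
taking $\wt\Gamma_0,\wt\Gamma_1,\wt\Gamma_\infty$ to the graphs of the constants $0,1,\infty$. In terms of it, $\wt\Gamma_h$ is the graph of a lift $\wt h$ of $h$. By (D3) and (D1), $\wt\Phi_p=\wt p\times\PP^1$ for some section $\wt p$ of $\wt C$. The given section through $(p,h(p))$ lies on both curves, so it is $(\wt p,\wt h(\wt p))$. This section depends only on the point $(p,h(p))$ of $\Sigma$, which means that \eqref{eq:incidence} holds. Thus we have a deformation of the marked curve $(C,P,\F)$. By proposition~\ref{prop:marking}, there is a derivation $\delta$ and an isomorphism $\alpha:\wt C\cong C^\delta$ under which
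\begin{equation}\label{eq:matched}
\wt p=p^\delta,\qquad\wt h=h^\delta\qquad(p\in P,\ h\in\F).
\end{equation}

By lemma~\ref{lemma:skeleton}, there is an isomorphism $(\wt V,\wt C)\cong(V^\delta,C^\delta)$. It restricts to $\alpha$, because $H^0(C,T_C)=0$. We use it to make the identifications
$$\wt V=V^\delta,\qquad\wt W=W^\delta,\qquad\wt E=E^\delta=C^\delta\times\PP^{n-2}.$$

\medskip
{\em Step 4: The three lines are twists.}
Let $c\in\{0,1,\infty\}$. By (D1), $\wt L_c'$ maps isomorphically onto a deformation $\wt L_c\subset V^\delta$ of $L_c$. Since $N_{F/V}$ has degree $-1$ on $L_c$, lemma~\ref{lemma:confine} gives $\wt L_c\subset F^\delta$.

By (D4), $\wt L_c'$ meets $E^\delta$ in a section above $\tau$. The image of this section in $V^\delta$ lies on $\wt L_c$ and on $C^\delta$, and hence on $F^\delta\cap C^\delta$. Near $\tau$, the last intersection is the section $\tau^\delta$. Therefore $\tau^\delta\subset\wt L_c$. In the same way $\tau_c^\delta\subset\wt L_c$. From the exact sequence
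$$0\to\OO(1)^{\oplus(n-2)}\to N_{L_c/V}\to\OO(-1)\to0$$
we see that $H^0(L_c,N_{L_c/V}(-\tau-\tau_c))=0$. So $\wt L_c=L_c^\delta$ by lemma~\ref{lemma:confine}, and then $\wt L_c'=(L_c')^\delta$ by (D2).

\medskip
{\em Step 5: Everything else is a twist.}
The point $r_c$ lies on $L_c'$ and on $\Gamma_c$. So $\wt r_c$ lies on $(L_c')^\delta$ and on $\wt\Gamma_c\subset E^\delta$. By (D4), $\wt r_c=r_c^\delta$. Now $\wt\Gamma_c$ is the graph of a morphism $C^\delta\to\PP^{n-2}_A$, which is constant by (D3). Since it passes through $r_c^\delta$, we have
$$\wt\Gamma_c=\Gamma_c^\delta\qquad(c=0,1,\infty).$$
Consequently $\wt S=S^\delta$, and \eqref{eq:triv} is the twist of the original trivialization of $S$. Equation \eqref{eq:matched} now says that $\wt\Phi_p=\Phi_p^\delta$, that $\wt\Gamma_h=\Gamma_h^\delta$, and that the given section through $(p,h(p))$ is its twist. This accounts for all the curves and points of the configuration.
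\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:main}]
The variety $X'$ of construction~\ref{constr:main} is obtained from $X$ by blowing up points and smooth curves. Lemmas~\ref{lemma:blowup} and~\ref{lemma:skeleton} give
$$H^0(X',T_{X'})\subseteq H^0(W,T_W)=H^0(V,T_V\langle C\rangle)=0 .$$
By lemma~\ref{lemma:config} and proposition~\ref{prop:key}, every deformation of $X'$ is isomorphic to some $(X')^\delta$. In other words, $\kappa$ is surjective. The last statement follows because $\Qb$ and $\Fb$ have no nonzero derivations.
\end{proof}

\section{Moduli of a birational class}

\subsection{The lower bound}

To finish the proof of theorem~\ref{thm:moduli}, we need a quantitative form of Shimura's theorem. This is known from the work of Buium \cite{buium}, but a direct argument is short enough to give here.

\begin{prop}\label{prop:lower}
Let $Y$ be a smooth projective complex variety. Let $k\subset\C$ be an algebraically closed subfield, of least possible transcendence degree $d$, over which $Y$ has a model $Y_k$. Then $\kappa:\Der(k)\to H^1(Y_k,T_{Y_k})$ is injective. In particular, $d\le\dim H^1(Y,T_Y)$.
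\end{prop}

\begin{proof}
Realize $Y_k$ as the geometric generic fibre of a smooth projective family $\pi:\Y\to B$, where $B$ is a smooth affine $\Qb$-variety of dimension $d$. The inclusion $k\subset\C$ gives a point $b\in B(\C)$ with $\Y_b\cong Y$. After shrinking $B$, we can assume that the sheaves $R^i\pi_*T_{\Y/B}$ are locally free, and that the Kodaira--Spencer map $T_B\to R^1\pi_*T_{\Y/B}$ has constant rank.

Suppose that its kernel is nonzero. Integrating a local section of the kernel gives a holomorphic disk through $b$, along which the Kodaira--Spencer map vanishes. A family of compact complex manifolds with vanishing Kodaira--Spencer map and constant $\dim H^1(T)$ is locally trivial \cite[thm 4.6]{kodaira}. So the set
$$Z=\{b'\in B(\C)\mid \Y_{b'}\cong Y\}$$
is uncountable. It is the image of a scheme of isomorphisms, which is a countable union of schemes of finite type. Thus $Z$ is a countable union of constructible sets, and so it contains a locally closed subvariety of dimension one. Some $u\in\Qb[B]$ is nonconstant on this subvariety, so it takes an algebraic value at some $b'\in Z$. The point $b'$ lies on a proper closed subset of $B$ defined over $\Qb$. Therefore $Y\cong\Y_{b'}$ has a model over a field of transcendence degree less than $d$, which is a contradiction.
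\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:moduli}]
The proposition shows that $\dim H^1(Y,T_Y)\ge t(X)$ for every smooth projective $Y$ birational to $X$. Conversely, by resolution of singularities, there is an algebraically closed field $k\subset\C$ of transcendence degree $t(X)$, and a smooth projective $k$-variety whose base change to $\C$ is birational to $X$. Apply theorem~\ref{thm:main} to this variety to obtain $X'$, and set $Y=X'_\C$. Then
$$\dim H^1(Y,T_Y)\le\dim_k\Der(k)=t(X).$$
This proves the second statement, and the first is the case $t(X)=0$.

Since equality holds, $\kappa$ is bijective for $X'$. Spread $X'$ out to a family over a smooth $\Qb$-variety $B$ of dimension $t(X)$, with fibre $Y$ at $b\in B(\C)$. The Kuranishi space of $Y$ is a closed analytic subgerm of $(H^1(Y,T_Y),0)$. The classifying map from $(B,b)$ to $(H^1(Y,T_Y),0)$ factors through it and has bijective differential. So the Kuranishi space is the whole germ. This proves the third statement.

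A curve of positive genus over $\Qb$ is its own unique smooth projective model, and it is not rigid. For a surface $V$ and a point $p$, the map $H^1(V,T_V\langle p\rangle)\to H^1(V,T_V)$ is surjective. So by lemma~\ref{lemma:blowup}, blowing up a point does not decrease $\dim H^1(T)$. Every smooth projective model of a K3 surface is obtained from it by blowing up points, so it has $\dim H^1(T)\ge20$. Since there are K3 surfaces over $\Qb$, the first two statements fail in dimension $2$ as well.
\end{proof}

\subsection{Families and motives}

Theorem~\ref{thm:moduli} says that in dimension at least $3$, rigidity places no restriction on the birational type beyond the one found by Shimura. For instance, there are rigid varieties of every Kodaira dimension in each such dimension, as was shown by explicit constructions in \cite{bc,bg}. Nor does rigidity restrict the motives that can occur in cohomology.

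\begin{cor}
Every smooth projective variety over $\Qb$ is the image of a rigid variety under a morphism. Every Chow motive over $\Qb$ is, up to a Tate twist, a direct summand of the motive of a rigid rational variety.
\end{cor}

\begin{proof}
For the first statement, apply theorem~\ref{thm:main} to $X\times\PP^3$. For the second, we may twist so that the motive is a summand of the motive of a smooth projective scheme $X$. Embed $X$ in $\PP^m$, with $m\ge3$ and all components of codimension at least $2$. Blow up $\PP^m$ along $X$, and apply theorem~\ref{thm:main} to the result. By the blow up formula \cite{manin}, the motive of a blow up contains, as direct summands, the motive of the original variety and a Tate twist of the motive of the centre.
\end{proof}

There is also a version with parameters. It shows that any family of varieties over $\Qb$, with fibres of dimension at least $3$, is generically birational to one which contains all small deformations of its members.

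\begin{cor}
Let $\X\to B$ be a smooth projective morphism of smooth $\Qb$-varieties, with connected fibres of dimension at least $3$. There is a dominant \'etale map $B'\to B$, a smooth projective family $\X'\to B'$, and a fibrewise birational morphism $\X'\to\X\times_BB'$, such that the Kodaira--Spencer map of $\X'\to B'$ is surjective at every point.
\end{cor}

\begin{proof}
Apply theorem~\ref{thm:main} to the geometric generic fibre. The centres of the blow ups are defined over a finite extension of $\Qb(B)$, so the construction spreads out over some $B'$ which is \'etale over $B$. By section~\ref{sect:twists}, the Kodaira--Spencer map is surjective at the generic point. It is surjective everywhere after shrinking $B'$.
\end{proof}

\end{document}
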